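\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\HF}{\widehat{HF}}
\newcommand{\CF}{\widehat{CF}}
\renewcommand{\d}{\partial}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}

\title[The computational complexity of tightness]{The computational complexity of tightness \\ and of the Heegaard Floer contact invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that it is PSPACE-hard to decide whether an open book supports a tight contact structure, and that it is PSPACE-complete to decide whether its Heegaard Floer contact invariant vanishes. Both statements hold already for integral homology spheres. The proof builds contact manifolds in which a computation is carried out by an isotopy. A small example is worked out at the end.
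\end{abstract}

\maketitle

\section{Introduction}

The group $\HF(Y)$ has been known to be combinatorial for twenty years \cite{SW}, as has knot Floer homology \cite{MOS}. A contact structure $\xi$ on $Y$ determines a class $c(\xi)\in\HF(-Y)$, which is zero if $\xi$ is overtwisted \cite{OS2}. Plamenevskaya \cite{Pl} proved that this class is combinatorial too: the Heegaard diagram that Honda, Kazez and Mati\'c \cite{HKM2} attach to an open book can be made nice without losing the generator that represents $c(\xi)$. This gives a finite procedure which starts from an open book and, when it succeeds, proves that $\xi$ is tight.

The procedure is expensive (see \cite{HKL} for an analysis of the Sarkar--Wang algorithm), and so are the other general approaches to tightness. The right-veering criterion \cite{HKM1} refers to all supporting open books. Honda's state traversal for handlebodies \cite{Ho2} explores an exponentially large graph, and the spectral order \cite{KMVW} is defined by exponentially large complexes. One would like to know whether some practical criterion reads tightness, or at least the vanishing of $c(\xi)$, from the monodromy. Experience with smooth 3-manifolds gives some hope, since recognizing the 3-sphere \cite{Sc} or a fibered manifold \cite{Ba} is in NP. Several other problems about 3-manifolds and links are NP-hard \cite{AHT, La}, but we know of no earlier lower bound for tightness or for the contact invariant.

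We show that the vanishing of $c(\xi)$ is a PSPACE-complete problem, and that tightness is PSPACE-hard. Thus every computation that uses polynomial memory, however long it runs, can be turned into the question whether one open book of polynomial size is tight. Unless $\mathrm{NP}=\mathrm{PSPACE}$, neither tightness nor overtwistedness can always be certified by a short proof.

It would not be enough to encode a hard problem in a Floer complex, because there are tight contact structures with $c(\xi)=0$ \cite{Gh}. We therefore build a diagram whose algebraic relations all have geometric reasons. It is the Honda--Kazez--Mati\'c diagram of many partial open books at once, one for each state of a machine. A step of the machine gives a relation $\d\y=\x+\x'$ between two contact generators, and the two contact structures are then isotopic. The isotopy is the familiar shuffling of two basic slices in a solid torus \cite{Ho1}. If the machine can reach a final state, these isotopies lead to an overtwisted disk. If it cannot, the set of reachable states is a cocycle that detects the contact class. This picture is close in spirit to \cite{Ho2}.

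A second difficulty is that these manifolds have boundary, and gluing can destroy tightness. We close them up by extending to partial open books an observation of Ozsv\'ath and Szab\'o \cite{OS2}: $(-1)$-surgery on a fibered knot in $S^3$ produces an open book that supports a tight contact structure.

The results are stated in the next section and proved in Sections 3--6.

\section{The Main Result}

All Floer homology groups have $\Z/2$ coefficients. We assume familiarity with convex surfaces \cite{Gi1, Ho1}, and use Giroux's flexibility theorem to adjust characteristic foliations without further comment.

We begin with the construction of \cite{HKM3}, in the language of contact handles \cite{Oz}. A {\em partial open book} $(S;a,b)$ is a compact oriented surface $S$ without closed components, with two families $a_1,\dots,a_n$ and $b_1,\dots,b_n$ of disjoint proper arcs such that $\d a_i=\d b_i$. Here $b_i$ plays the role of the image of $a_i$ under the monodromy. Let $H(S)$ be the tight handlebody $S\times[0,1]$, with $\d S\times[0,1]$ collapsed to the dividing set $\d S$. The contact manifold $M$ of the partial open book is obtained from $H(S)$ by attaching contact 2-handles along the curves $a_i\times\{1\}\cup b_i\times\{0\}$.

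To get a sutured Heegaard diagram, draw $b_i$ so that it leaves each endpoint on the right of $a_i$. (If $b_i$ veers to the left, this costs an extra crossing.) For each $i$, attach a band to $S$ at the two points of $\d a_i$, and close up $a_i$ and $b_i$ through the band to curves $\alpha_i$ and $\beta_i$. They cross once in the band, at a point $x_i$. Two of the quadrants at $x_i$ meet the boundary. The other two continue the wedges between $a_i$ and $b_i$, and a polygon that fills one of them has a terminal corner at $x_i$. The generator $(x_1,\dots,x_n)$ is a cycle. Its class $EH(M)\in SFH(-M)$ vanishes if $M$ is overtwisted \cite{HKM3}.

Attaching a band to $S$ away from the arcs adds a contact 1-handle to $M$ and does not change the chain complex. If $(S,h)$ is an open book for $(Y,\xi)$ and $b_i=h(a_i)$, then $M$ embeds in $(Y,\xi)$. If in addition the arcs $a_i$ cut $S$ into a disk, we recover the diagram of \cite{HKM2}, and $EH(M)=c(\xi)$. We write $c^+(\xi)$ for the image of $c(\xi)$ in $HF^+(-Y)$.

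As input to an algorithm, an open book is a triangulated surface together with a word in Dehn twists. Each twisting curve is given by the list of edges that it crosses.

Our source of hardness is the constraint logic of Hearn and Demaine. A {\em constraint graph} is a trivalent graph $G$ without loops, whose edges have weight 1 (light) or 2 (heavy). Each vertex is either an OR vertex, with three heavy edges, or an AND vertex, with one heavy and two light edges. An orientation of the edges is {\em legal} if the incoming edges at every vertex have total weight at least 2. Given a legal orientation, we say that an edge $e_*$ {\em can be reversed} if there is a sequence of legal orientations, starting with the given one and changing one edge at a time, in which $e_*$ changes direction. Deciding whether $e_*$ can be reversed is PSPACE-complete \cite{HD}.

\begin{theorem}\label{hard} There is a polynomial time algorithm which takes a constraint graph, a legal orientation and an edge $e_*$, and returns an open book for a closed contact manifold $(Y,\xi)$ with the following properties.
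\begin{enumerate}
\item $Y$ is the result of $(-1)$-surgery on a knot in $S^3$.
\item If $e_*$ can be reversed, then $\xi$ is overtwisted.
\item If $e_*$ cannot be reversed, then $c^+(\xi)\neq0$. In particular, $c(\xi)\neq 0$ and $\xi$ is tight.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{upper} Given an open book for $(Y,\xi)$, one can decide in polynomial space whether $c(\xi)=0$.
\end{theorem}

\begin{corollary} For closed contact 3-manifolds given by open books, deciding whether $c(\xi)=0$ is PSPACE-complete. Deciding whether $\xi$ is tight is PSPACE-hard, and so is deciding whether two contact manifolds are contactomorphic.
\end{corollary}

\begin{proof} Since PSPACE is closed under complements, only the last claim needs an argument. Let $\xi_0$ be the overtwisted structure on $S^3$ homotopic to the standard one. By \cite{El}, $\xi$ is overtwisted if and only if $(Y,\xi)$ is contactomorphic to $(Y,\xi)\#(S^3,\xi_0)$. An open book for the latter is a boundary connected sum with a fixed open book.
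\end{proof}

\begin{remark} Theorem \ref{hard} shows that every property which follows from $c^+(\xi)\neq0$ and implies tightness is PSPACE-hard. For example, it is PSPACE-hard to distinguish spectral order $0$ from spectral order $\infty$. We prove no upper bound for tightness itself. The theorem also says nothing about fillability, or about contact structures on one fixed manifold.
\end{remark}

\section{The Construction}

Our diagram is assembled from annuli. For $k\geq1$, let
$$
Q_k=\{(x,y)\in\R^2 : 0\leq x+y\leq k\}\,/\,(x,y)\sim(x+k,y-k).
$$
For $i\in\Z/k$, mark the boundary points $o_i=(i,-i)$ and $t_i=(i,k-i)$. The vertical arc $A_i=\{x=i\}$ and the horizontal arc $B_i=\{y=-i\}$ both run from $o_i$ to $t_i$, and $B_i$ is the image of $A_i$ under the right-handed Dehn twist. We call the pair $(A_i,B_i)$ a {\em strand}, and $o_i$, $t_i$ its {\em ends}.

For $i\neq j$, the arcs $A_i$ and $B_j$ meet at one point $w_{ij}$. Choosing representatives with $i<j<i+k$, we see an embedded rectangle
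$$
\rho_{ij}=[i,j]\times[-i,k-j].
$$
With the conventions of Section 2, the southwest and northeast corners of a rectangle are its terminal corners. So $\rho_{ij}$ goes from $\{w_{ij},w_{ji}\}$ to $\{o_i,t_j\}$, and $\rho_{ji}$ goes from the same pair to $\{t_i,o_j\}$. These are the only rectangles whose terminal corners are both ends of strands.

We also need the mirror image $Q^-$ of $Q_1$, in which the two arcs differ by a left-handed twist. We draw them with an extra crossing near each end. Each of these crossings is the initial corner of a small bigon that terminates at the nearby end.

To {\em link} two ends means to join them by a band compatible with the orientations, continuing the $A$-arc to the $A$-arc and the $B$-arc to the $B$-arc. The arcs cross once in the band. We call this crossing a {\em node}, and identify it with each of the two ends.

Now fix a constraint graph $G$, a legal orientation and an edge $e_*$. A {\em demand} at a vertex is a minimal set of incident edges of total weight 2. An OR vertex has three demands, each consisting of one edge. An AND vertex has two: demand 1 is the heavy edge, and demand 2 is the pair of light edges. A {\em state} is an orientation of $G$ with a choice of one demand at each vertex $v$, all of whose edges point to $v$. A {\em move} passes from a state to a state by reversing one edge or changing one demand.

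Choose a state $s_0$ with the given orientation. Call a state {\em final} if $e_*$ has the direction opposite to the one in $s_0$. Then $e_*$ can be reversed if and only if a final state can be reached from $s_0$. Indeed, the orientation of a state is legal. Conversely, before a legal reversal of an edge pointing to $v$, we can change the demand at $v$ to one that is still met after the reversal.

Take a copy $Q(e)$ of $Q_2$ for each edge $e$, with strands indexed by the endpoints of $e$. Take a copy $Q(v)$ of $Q_2$ or $Q_3$ for each vertex $v$, with strands indexed by the demands at $v$. A state selects one strand in each of these annuli, namely the head of the edge or the chosen demand. We call the end $o_i$ {\em active} if strand $i$ is selected, and the end $t_i$ active if it is not.

For each vertex $v$ and incident edge $e$, link the end $o_v$ of $Q(e)$ to an end of $Q(v)$, as follows. At an OR vertex, use $t_i$, where $i$ is the demand $\{e\}$. At an AND vertex, use $t_1$ for the heavy edge, and use $t_2$ and $o_1$ for the two light edges. In all cases the chosen end of $Q(v)$ is inactive exactly when $v$ demands $e$. Hence
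\begin{equation}\label{valid}
\begin{gathered}
\text{a selection of strands is a state if and only if}\\
\text{each of these links has at least one active end.}
\end{gathered}
\end{equation}

The links arrange the strands in paths. Each path consists of two or three strands, which lie in different annuli. Close each path into a cycle by linking its two free ends to the ends of a new copy of $Q_1$. We make one modification. If $v_*$ is the head of $e_*$ in $s_0$, the end $t_{v_*}$ of $Q(e_*)$ is a free end of its path, and we insert a copy of $Q^-$ between this end and $Q_1$.

We call the resulting cycles {\em chains}. Along each chain the $A$-arcs form a closed curve $\alpha$, and the $B$-arcs form a closed curve $\beta$. This is our sutured diagram $\cD$. Its size is linear in the size of $G$.

Given a state $s$, direct each strand of a path towards its active end. By \eqref{valid}, two consecutive strands never point away from each other. So all strands of the path point towards a single node, which may be at an end of the path. These nodes, one on each chain, form a generator $\x(s)$, and $\x(s)$ determines $s$. We record two consequences of \eqref{valid}.

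\begin{itemize}
\item[(i)] Changing the selected strand of an annulus from $i$ to $j$ is a move if and only if $\x(s)$ contains the nodes $o_i$ and $t_j$ of that annulus. The move replaces them by $t_i$ and $o_j$.
\item[(ii)] The generator $\x(s)$ contains a node at an end of $Q^-$ if and only if $s$ is final.
\end{itemize}
For (i), note that $o_i$ and $t_j$ are the two ends that become inactive. This is allowed exactly when their partners in the paths, if any, are active.

Cut $\cD$ across the bands that contain the points of $\x(s)$. What remains is a partial open book, with one pair of arcs for each chain. Its Heegaard diagram is $\cD$, and its contact generator is $\x(s)$. Let $M(s)$ be the corresponding contact manifold.

\begin{lemma}\label{cocycle} If no final state can be reached from $s_0$, then $EH(M(s_0))\neq0$.
\end{lemma}

\begin{proof} Every chain passes through a copy of $Q_1$, where both of its curves have boundary regions on both sides. So $\cD$ has no non-zero periodic domains. The regions that miss the boundary are unit squares and the two bigons of $Q^-$. Thus $\cD$ is nice, and the differential counts empty embedded rectangles and bigons \cite{SW, Ju}. Each of these lies in a single annulus, since interior regions of different annuli touch only at nodes.

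Let $X$ be the set of generators $\x(s)$ with $s$ reachable from $s_0$. Suppose that a polygon goes from a generator $\y$ to $\x(s)\in X$. By (ii), it is not a bigon. So it is a rectangle $\rho_{ij}$, and $\y$ is obtained from $\x(s)$ by replacing $o_i,t_j$ with $w_{ij},w_{ji}$. All other points of $\y$ are nodes, and a node is neither an initial corner nor an interior point of a polygon. Hence $\rho_{ij}$ and $\rho_{ji}$ are the only polygons that start at $\y$, and both are empty. By (i),
$$
\d\y=\x(s)+\x(s'),
$$
where $s'$ differs from $s$ by a move. Thus every boundary contains an even number of elements of $X$, and $\x(s_0)$ is not a boundary.
\end{proof}

\section{Moves and Isotopies}

A {\em port} is a simple closed curve on the convex boundary of a contact manifold which meets the dividing set transversely in two points, labelled $o$ and $t$. Each strand of an annulus $Q$ gives a port $\Lambda_i=A_i\times\{1\}\cup B_i\times\{0\}$, which is a longitude of the solid torus $H(Q)$. To build $M(s)$ from the solid tori $H(Q)$, we attach a contact 1-handle at every node that is not in $\x(s)$. Then, for each chain, we attach a contact 2-handle along the band sum of its ports.

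\begin{lemma}\label{nbhd} A port $L\subset\d N$ has a neighborhood $U\subset N$, meeting $\d N$ in an annulus around $L$, such that $(U,L)$ is contactomorphic to $H(Q_1)$ with its port. The labels can be matched.
\end{lemma}

\begin{proof} We may assume that an annulus around $L$ is ruled by Legendrian copies of $L$. Near $L$, the manifold $N$ is then modelled on $S^1\times\{y\leq0\}$ with the contact form $\cos\theta\,dx-\sin\theta\,dy$, and $L=\{x=y=0\}$. Let $U=S^1\times\Delta$, where $\Delta$ is a small convex disk in the half-plane with a flat side on $\{y=0\}$ around the origin. The radial vector field centered at an interior point of $\Delta$ is contact. It shows that $\d U$ is convex, with two longitudinal dividing curves, each meeting $L$ once. Since $U$ is tight and $L$ is a longitude, $(U,L)$ is $H(Q_1)$ or $H(Q^-)$ with its port.

The answer is the same for all ports, so we can find it when $N$ is a standard ball. In that case a contact 2-handle along $L$ produces the tight $S^2\times[0,1]$. On the other hand, $H(Q^-)$ with a 2-handle along its port is overtwisted, since it is the complement of a ball in the open book of the negative Hopf band. So the model is $H(Q_1)$. Finally, $Q_1$ has an orientation-preserving symmetry that exchanges the ends of its strand.
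\end{proof}

There are two ways to {\em join} a pair of disjoint ports. We can attach a contact 1-handle at the two points labelled $t$, and then a contact 2-handle along the band sum of the ports. Or we can do the same with the points labelled $o$. In both cases the two handles form a thickened annulus
$$
W=S^1\times[0,1]\times[-1,1],
$$
attached along $S^1\times\{0,1\}\times[-1,1]$ to neighborhoods of the ports. The attaching map is the same in both cases, since it matches the labels and the positive regions. The new part of the dividing set is also the same, namely $\{o,t\}\times[0,1]\times\{\pm1\}$: two of these arcs run along the 1-handle, and the others cross the two faces of the 2-handle.

We thus have two contact structures $\eta_o$ and $\eta_t$ on $W$, which we take to agree along $\d W$. The subscript is the label at which there is {\em no} 1-handle. By Lemma \ref{nbhd}, one model $(W,\eta_o,\eta_t)$ serves for all pairs of ports. Orient each port so that it runs from $o$ to $t$ in the positive region. The relative Euler classes of $\eta_o$ and $\eta_t$ differ by an element of $H^2(W,\d W)=H_1(W)$. This element is $m$ times the class of the port, for a universal integer $m$.

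\begin{lemma}\label{move} If $s$ and $s'$ differ by a move, then $M(s)$ and $M(s')$ are contactomorphic.
\end{lemma}

\begin{proof} Suppose that the move changes the selected strand of an annulus $Q$ from $i$ to $j$. These two strands lie on different chains, and each of the two chains visits $Q$ once. Let $N$ be the union of all the solid tori other than $H(Q)$, with 1-handles attached at the nodes of these two chains other than $o_i,t_i,o_j,t_j$. By (i), these 1-handles are present for both $s$ and $s'$. The remaining strands of the two chains combine into two disjoint ports $L_i,L_j\subset\d N$. Label their points by the ends of $Q$ to which they are linked.

Join $L_i$ to $\Lambda_i$ and $L_j$ to $\Lambda_j$, using copies $W_i$ and $W_j$ of $W$. For $s$ we put the structures $(\eta_o,\eta_t)$ on $(W_i,W_j)$, and for $s'$ we put $(\eta_t,\eta_o)$. All further handles are attached away from the four ports, in the same way for $s$ and $s'$. Let $U_i,U_j\subset N$ be the neighborhoods given by Lemma \ref{nbhd}. It suffices to show that the two contact structures on
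$$
T=U_i\cup W_i\cup H(Q)\cup W_j\cup U_j
$$
are isotopic relative to the boundary.

The manifold $T$ consists of three solid tori joined along longitudinal annuli, so it is a solid torus. It has two dividing curves: the three curves through the points $o$ merge into one, and so do the three curves through the points $t$.

Both structures on $T$ come from partial open books with the same diagram, which consists of $Q_2$ with each strand closed up by a copy of $Q_1$. This diagram has five generators, and its only non-zero differential is
$$
\d\{w_{ij},w_{ji}\}=\{o_i,t_j\}+\{t_i,o_j\}.
$$
The two terms on the right are the two contact generators. Neither is a boundary, so both structures are tight.

Their relative Euler classes differ by $m([\Lambda_i]-[\Lambda_j])$. This is zero, because the oriented ports $\Lambda_i$ and $\Lambda_j$ are parallel. Tight contact structures on a solid torus with a fixed convex boundary and two dividing curves are determined, up to isotopy relative to the boundary, by the relative Euler class \cite{Gi2, Ho1}. The lemma follows.
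\end{proof}

\begin{lemma}\label{ot} If $s$ is final, then $M(s)$ is overtwisted.
\end{lemma}

\begin{proof} By (ii), one of the two nodes at the ends of $Q^-$ carries no 1-handle. So the port of $H(Q^-)$ is joined, in the above sense, to the port formed by the other strands of its chain. By Lemma \ref{nbhd}, $M(s)$ contains a solid torus $T^-=H(Q^-)\cup W\cup H(Q_1)$. It has two dividing curves, and each meets a longitude once.

The diagram of $T^-$ has four generators, which cancel in pairs through the two bigons. Hence $SFH(-T^-)=0$. A solid torus with two essential non-meridional sutures is taut, so its sutured Floer homology is non-zero \cite{Ju}. The dividing curves of $T^-$ are therefore meridians. A Legendrian realization of a meridian disjoint from them bounds an overtwisted disk.
\end{proof}

\section{Closing Up}

We now embed $M(s_0)$ in a closed contact manifold. Baldwin and Sivek \cite{BS} compare $EH$ with the twisted contact class of a different closure. The closure used here is a homology sphere, and comes with an explicit open book.

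Let $(S;a,b)$ be the partial open book of $M(s_0)$. It has the following property:
\begin{itemize}
\item[($*$)] there are disjoint proper arcs $d_1,\dots,d_n\subset S$ such that $d_i$ meets $b_i$ once, and misses the other arcs $b_j$ and all the arcs $a_j$.
\end{itemize}
Indeed, we can take for $d_i$ a vertical arc in the copy of $Q_1$ on the $i$-th chain.

\begin{lemma}\label{sphere} In polynomial time one can construct an open book $(S',h)$ for $S^3$ such that $S'$ is obtained from $S$ by attaching bands, $h(a_i)=b_i$ for all $i$, and the surface $F$ obtained by cutting $S'$ along the arcs $a_i$ is connected, with connected boundary and positive genus.
\end{lemma}

\begin{proof} Recall that attaching a band to a page, and composing the monodromy on either side with a twist of either sign along a curve that crosses the band once, does not change the 3-manifold. This is Hopf plumbing.

Attach bands to $S$ so that the surface $S_0$ obtained by cutting along the arcs $d_i$ is connected. Write $S_0$ as a disk with bands. Plumbing once for each band gives a monodromy $\phi$, supported in the interior of $S_0$, such that $(S_0,\phi)$ is an open book for $S^3$.

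Let $a_i^+$ and $b_i^+$ be push-offs of $a_i$ and $b_i$, with their common endpoints moved slightly along the orientation of $\d S$. Each push-off crosses the original arc once. Attach a band $E_i$ at these new endpoints, and let $\gamma_i$ and $\gamma_i'$ be the closed curves formed by its core with $a_i^+$ and $b_i^+$. Let $e_i$ be the arc which starts at one endpoint of $a_i$, follows $\d S$ to the nearby foot of $E_i$, crosses $E_i$, and follows $\d S$ to the other endpoint. Resolving the single crossing shows that the right-handed twists satisfy
$$
\tau_{\gamma_i}(a_i)=e_i=\tau_{\gamma_i'}(b_i).
$$
For $j\neq i$, the curve $\gamma_j$ misses $a_i\cup\gamma_i$, and $\gamma_j'$ misses $b_i\cup\gamma_i'$. Also $\phi$ fixes $e_i$. So
$$
h=\Big(\prod\tau_{\gamma_i'}^{-1}\Big)\circ\phi\circ\Big(\prod\tau_{\gamma_i}\Big)
$$
takes each $a_i$ to $b_i$. This open book is obtained from $(S_0,\phi)$ by Hopf plumbings. We first add the bands $E_i$, with the curves $\gamma_i$. We then restore the bands dual to the arcs $d_i$, with the curves $\gamma_i'$. Property ($*$) says exactly that this is possible.

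The cut surface $F$ is connected, because $E_i$ joins the two sides of $a_i$. Every component of $\d F$ contains an arc of the boundary of the page. So we can make $\d F$ connected, and the genus positive, by further plumbings along arcs in $F$. We compose the new twists on the right, which preserves $h(a_i)=b_i$. The number and the lengths of all curves used are polynomial.
\end{proof}

Let $K\subset S^3$ be the curve $\d F$, pushed slightly into $F$. Put $h'=h\circ\tau_K$, and let $(Y,\xi)$ be supported by $(S',h')$. The page framing of $K$ is its Seifert framing, so $Y=S^3_{-1}(K)$. The dual knot $K'\subset Y$ is isotopic to the copy of $\d F$ on a page. We still have $h'(a_i)=b_i$, so $M(s_0)$ embeds in $(Y,\xi)$.

The knot $K'$ filters $\CF(-Y)$. The next lemma holds for any knot $K\subset S^3$.

\begin{lemma}\label{inject} Let $\cG\subset\CF(-Y)$ be the lowest level of this filtration that has non-zero homology. Then $H_*(\cG)\to HF^+(-Y)$ is injective.
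\end{lemma}

\begin{proof} The manifold $-Y$ is $(+1)$-surgery on the mirror of $K$. Let $C$ be a reduced model for $CFK^\infty$ of the mirror, and let $r$ be the genus of $K$. Then $C$ is supported in $|i-j|\leq r$, and $C\{i=0,\ j=-r\}\neq0$.

We use the theorem of Hedden and Levine \cite[Theorem 1.1]{HL}. For large $p$, take copies $\cA_s$ ($-p\leq s\leq p$) and $\cB_s$ ($-p<s\leq p$) of $C$. Form the mapping cone of the identity maps $\cA_s\to\cB_s$ and the flip maps $\cA_s\to\cB_{s+1}$, with the filtrations
\begin{align*}
\cI&=\max(i,\ j-s), & \cJ&=\max(i-1,\ j-s)+s && \text{on } \cA_s,\\
\cI&=i, & \cJ&=i-1+s && \text{on } \cB_s.
\end{align*}
The theorem says that this cone is doubly filtered homotopy equivalent to $CFK^\infty(-Y,K')$. In particular, $\{\cI=0\}$ computes $\HF(-Y)$ and $\{\cI\geq0\}$ computes $HF^+(-Y)$. We mark these two parts of $\cA_s$ and $\cB_s$ by a hat and a plus.

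For $q\leq-r$, the complex $\{\cI=0,\ \cJ\leq q\}$ consists of the $\widehat\cA_s$ and $\widehat\cB_{s+1}$ with $s\leq q$, and of the part $C\{i=0,\ j\leq q\}$ of $\widehat\cA_{q+1}$. The flip map $\widehat\cA_s\to\widehat\cB_{s+1}$ is a quasi-isomorphism for $s\leq-r$. So the projection to $C\{i=0,\ j\leq q\}$ is a quasi-isomorphism. It follows that $\cG$ is the level $q=-r$.

The projection of $\{\cI\geq0\}$ to $\cA^+_{1-r}$ is a chain map. So it is enough to show that the first map in the exact sequence
$$
0\to C\{i=0,\ j=-r\}\to\cA^+_{1-r}\to C\{j\geq1-r\}\to0
$$
is injective on homology. The last complex computes $HF^+(S^3)$. The surjection $HF^\infty(S^3)\to HF^+(S^3)$ factors through $H_*(\cA^+_{1-r})$, so the connecting homomorphism is zero.
\end{proof}

\begin{lemma}\label{closed} If $EH(M(s_0))\neq0$, then $c^+(\xi)\neq0$.
\end{lemma}

\begin{proof} Let $g$ be the genus of $F$. Choose arcs $a_1',\dots,a_{2g}'$ that cut $F$ into a disk. Since $\d F$ is connected, we can put all their endpoints in a short interval $J\subset\d F\cap\d S'$. Together with the $a_i$, they cut $S'$ into a disk.

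Consider the diagram of \cite{HKM2} for $(S',h')$ and these arcs. Its surface is the sutured Heegaard surface of $(S';a,b)$, capped off by a second copy $F_0$ of $F$. There are additional curves $\alpha_j'$ and $\beta_j'$. In $F_0$ they meet only at the points $c_j\in\alpha_j'\cap\beta_j'$, and they cut $F_0$ into $4g$ thin strips and a polygon containing the basepoint $z$. The generator $\x(s_0)\cup\{c_1,\dots,c_{2g}\}$ represents $c(\xi)$. This remains true after isotopies of the curves inside $S'$, since these amount to an isotopy of $h'$.

We first make $K'$ visible, by finger moves like those in \cite{BV}. In a thin collar $J\times[0,2]\subset S'$, the $\alpha'$-curves and the $\beta'$-curves each form $4g$ vertical arcs. Number them from left to right. The $k$-th $\beta'$-arc lies just to the right of the $k$-th $\alpha'$-arc, and the two continue the sides of a thin strip. Push the $\beta'$-arcs to the right, so that at height 1 they lie to the right of all the $\alpha'$-arcs. Below height 1, the $k$-th $\beta'$-arc now meets the $l$-th $\alpha'$-arc once if $k<l$, and misses it otherwise.

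Let $F^+=F_0\cup J\times[0,1]$. Move $z$ within its region to $\d F^+$, and put a basepoint $w$ at height 1 between the two groups of arcs. One of the arcs of $\d F^+$ between $z$ and $w$ meets only $\alpha'$-curves, and the other meets only $\beta'$-curves. So this doubly pointed diagram represents $K'=\d F^+$.

Let $\nu(\y)\leq2g$ be the number of points of a generator $\y$ in $F^+$. For a domain $\psi$ from $\y$ to $\y'$ with $n_z(\psi)=0$, we have
$$
n_w(\psi)=\nu(\y')-\nu(\y).
$$
Indeed, both sides count, with signs, the crossings of the $\alpha$-part of $\d\psi$ with $\d F^+$. To check the sign, note that a domain with a terminal corner at $c_j$ fills a thin strip, and so lies on the side of its $\alpha'$-arc that faces $w$. Thus the generators with $\nu=2g$ span the lowest level $\cG$ of the knot filtration. In such a generator, all points on $\alpha'$- and $\beta'$-curves lie in $F^+$.

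Let $\cG_0\subset\cG$ be spanned by the generators that contain all the $c_j$. Both initial quadrants at $c_j$ contain $z$. So a non-negative domain with $n_z=0$ that starts in $\cG_0$ vanishes on $F_0$, and is a domain of the sutured diagram. As in \cite[Theorem 4.5]{HKM3}, $\cG_0$ is therefore a subcomplex, isomorphic to the complex of $\cD$. We will arrange that it is a direct summand of $\cG$, by winding as in \cite{OS1}.

Choose closed curves $\zeta_j\subset S'$, away from the collar, such that $\zeta_j$ meets $\alpha_j'$ once and misses all other $\alpha$- and $\alpha'$-curves. Take two thin parallel annuli along each $\zeta_j$. In the same way, take two annuli along each curve $h'(\zeta_j)$, which is dual to $\beta_j'$. We may assume that the annuli contain no intersection points of the diagram, and that the core of each has a test point lying in no other annulus. One annulus at a time, rotate the core through $N$ full turns, in opposite directions for the two annuli of a pair. Apply these isotopies to the $\alpha'$-curves for the first family of annuli, and to the $\beta'$-curves for the second. The new intersection points lie on primed curves and outside $F^+$, so $\cG$ keeps its generators.

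Since $Y$ is a homology sphere, two generators of $\cG$ are connected by a unique domain $\psi$ with $n_z(\psi)=0$. Let $f_j$ be the coefficient of the arc $\alpha_j'\setminus F^+$ in $\d\psi$. The winding changes the multiplicities of $\psi$ at the two test points of $\zeta_j$ by $Nf_j$ and $-Nf_j$. The same holds for $\beta_j'$. There are finitely many pairs of generators. So for large $N$, the boundary of a non-negative domain between generators of $\cG$ contains no arcs of primed curves outside $F^+$. (The number $N$ plays no role in the algorithm.)

Suppose that such a domain $\psi$ goes from $\y\in\cG$ to a generator of $\cG_0$. Every vertical arc has coefficient zero in $\d\psi$ at height 1. So its coefficient at height 0 is non-zero exactly when it carries a point of $\y$. At height 0, the $k$-th $\alpha'$-arc and the $k$-th $\beta'$-arc have the same coefficient up to sign, since the thin strip between them has the region of $z$ on both sides. Therefore the $\alpha'$-arcs and the $\beta'$-arcs that carry points of $\y$ have the same set of indices. But a point on the $l$-th $\alpha'$-arc lies on a $\beta'$-arc with a smaller index. So this set has no least element, and is empty. This means that $\y\in\cG_0$.

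Thus $\cG_0$ is a direct summand, and the contact generator is non-zero in $H_*(\cG)$. In particular, $\cG$ is the level considered in Lemma \ref{inject}, and $c^+(\xi)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hard}] The algorithm builds the partial open book of $M(s_0)$ and returns $(S',h')$. We have seen that $Y=S^3_{-1}(K)$. If $e_*$ can be reversed, a sequence of moves leads from $s_0$ to a final state. Then $M(s_0)$ is overtwisted by Lemmas \ref{move} and \ref{ot}, and so is $(Y,\xi)$, which contains it. Otherwise $c^+(\xi)\neq0$ by Lemmas \ref{cocycle} and \ref{closed}.
\end{proof}

\section{The Upper Bound}

For Theorem \ref{upper} we need a nice diagram of controlled size. In place of the finger moves of \cite{Pl, SW}, we pull back a grid from the torus. Nice diagrams were obtained from branched covers of grids in \cite{OSS}, and positive Heegaard diagrams are studied in \cite{He}.

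\begin{proof}[Proof of Theorem \ref{upper}] After positive stabilizations, the binding is a knot $K$. In polynomial time we can triangulate $Y$ with a page as a subcomplex. This gives a Heegaard diagram of polynomial size in which $K$ is an embedded curve on the Heegaard surface $\Sigma$. By finger moves as in the first step of \cite{SW}, we make every region a disk.

Orient the curves. Near a negative crossing of $\alpha$ and $\beta$, replace a small disk by a punctured torus through which the two arcs pass disjointly. In this torus add curves $\alpha'$ and $\beta'$ that meet once, such that $\alpha'$ misses $\alpha$ and meets $\beta$ once, and $\beta'$ misses $\beta$ and meets $\alpha$ once. Two handleslides and a destabilization restore the old diagram. Orient the new curves so that $\alpha'\cdot\beta=\alpha\cdot\beta'=1$. The restored crossing then has sign $-\alpha'\cdot\beta'$, so $\alpha'\cdot\beta'=1$. In this way we make all crossings positive, and the regions remain disks.

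The sides of each region now run, cyclically, forwards along $\alpha$, forwards along $\beta$, backwards along $\alpha$ and backwards along $\beta$. So there is a branched covering $\Sigma\to\R^2/\Z^2$ which takes the $\alpha$-edges to the horizontal circle through $0$, and the $\beta$-edges to the vertical one. It maps a region with $4k$ sides to the square as a $k$-fold cyclic cover branched at one point, the {\em center} of the region. The horizontal and vertical foliations lift to $\Sigma$, and their leaves are compact. Isotope $K$ to a staircase made of polynomially many short horizontal and vertical segments. We choose the centers and the horizontal segments to have distinct non-zero heights in $\R/\Z$, and make the same choice in the other direction.

Put a basepoint $z$ at every center, and put basepoints $z$ and $w$ alternately at the corners of $K$. The horizontal leaves through the basepoints cut $\Sigma$ into cylinders. Take one leaf in each cylinder as a new $\alpha$-curve, and define new $\beta$-curves from the vertical foliation in the same way. Up to isotopy the new systems contain the old ones, so they define the same handlebodies. Each component of the complement of either system contains exactly one $z$. We get a multi-pointed diagram for $(Y,K)$ of polynomial size, in which the centers are free basepoints.

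A region without a $z$ is flat and has convex right-angled corners, so it is a rectangle by the Gauss--Bonnet formula. Each curve has a region containing a $z$ on each of its sides, so there is no non-zero non-negative periodic domain that avoids the points $z$. Hence the differential that avoids these points counts empty rectangles \cite{SW}.

Let $C$ be this complex for $-Y$, with the Alexander filtration given by the points $w$ and by the page. The difference of the filtration levels of two generators is computable in polynomial time: it is the intersection number of the page with a 1-cycle that connects them along the $\alpha$- and $\beta$-curves. Up to filtered homotopy equivalence, the extra basepoints only tensor the knot filtration on $\CF(-Y)$ with a filtered vector space having zero differential \cite{MOST, BVV}. By the definition of the contact invariant \cite{OS2}, we thus have $c(\xi)\neq0$ if and only if $H_*(\cG)\to H_*(C)$ is non-zero, where $\cG$ is the lowest level with non-zero homology.

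Both the level $\cG$ and the rank of this map are determined by ranks of submatrices of the differential. These matrices have exponential size, and each entry is computable in polynomial time. The rank of an $N\times N$ matrix over $\Z/2$ can be found in space polynomial in $\log N$ \cite{Mu, Bo}. If we recompute each entry whenever it is needed, the whole calculation takes polynomial space.
\end{proof}

\section{An Example}

Let $G$ have two vertices $u$ and $v$, joined by three edges $e_*$, $f$ and $f'$. Direct $e_*$ towards $u$, and direct $f$ and $f'$ towards $v$.

Suppose first that $e_*$ is heavy and the other two edges are light, so that both vertices are AND vertices. The diagram $\cD$ has four chains. It is made of five copies of $Q_2$, four copies of $Q_1$ and one copy of $Q^-$. In the state $s_0$, the vertex $u$ demands $e_*$, and $v$ demands $f$ and $f'$. No move is possible, so no polygon ends at $\x(s_0)$. The resulting closed manifold has $c^+(\xi)\neq0$, and is tight.

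Now let all three edges be heavy. The two vertex annuli become copies of $Q_3$, and there are six chains. Let $u$ demand $e_*$ and let $v$ demand $f$. We can reverse $f'$, then change the demand at $u$ to $f'$, and then reverse $e_*$. This gives states $s_1,s_2,s_3$ and generators $\y_1,\y_2,\y_3$ with
$$
\d\y_k=\x(s_{k-1})+\x(s_k).
$$
The state $s_3$ is final, so a bigon in $Q^-$ gives a generator $\y_4$ with $\d\y_4=\x(s_3)$. Therefore
$$
\x(s_0)=\d(\y_1+\y_2+\y_3+\y_4).
$$
The first three terms correspond to three isotopies, each supported in a solid torus. The last one corresponds to the overtwisted disk of Lemma \ref{ot}.

\begin{thebibliography}{WWWW}

\bibitem{AHT} I.~Agol, J.~Hass, W.~Thurston, {\em The computational complexity of knot genus and spanning area}, Trans. Amer. Math. Soc. {\bf 358} (2006), 3821--3850.

\bibitem{BS} J.~Baldwin, S.~Sivek, {\em On the equivalence of contact invariants in sutured Floer homology theories}, Geom. Topol. {\bf 25} (2021).

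\bibitem{BV} J.~Baldwin, D.~S.~Vela-Vick, {\em A note on the knot Floer homology of fibered knots}, Algebr. Geom. Topol. {\bf 18} (2018).

\bibitem{BVV} J.~Baldwin, D.~S.~Vela-Vick, V.~V\'ertesi, {\em On the equivalence of Legendrian and transverse invariants in knot Floer homology}, Geom. Topol. {\bf 17} (2013).

\bibitem{Ba} F.~Baroni, {\em Fibredness of 3-manifolds is in NP}, arXiv:2606.23284.

\bibitem{Bo} A.~Borodin, {\em On relating time and space to size and depth}, SIAM J. Comput. {\bf 6} (1977), 733--744.

\bibitem{El} Y.~Eliashberg, {\em Classification of overtwisted contact structures on 3-manifolds}, Invent. Math. {\bf 98} (1989), 623--637.

\bibitem{Gh} P.~Ghiggini, {\em Infinitely many universally tight contact manifolds with trivial Ozsv\'ath--Szab\'o contact invariants}, Geom. Topol. {\bf 10} (2006).

\bibitem{Gi1} E.~Giroux, {\em Convexit\'e en topologie de contact}, Comment. Math. Helv. {\bf 66} (1991), 637--677.

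\bibitem{Gi2} E.~Giroux, {\em Structures de contact en dimension trois et bifurcations des feuilletages de surfaces}, Invent. Math. {\bf 141} (2000), 615--689.

\bibitem{HKL} J.~Hales, D.~Karabash, M.~Lock, {\em A modification of the Sarkar--Wang algorithm and an analysis of its computational complexity}, arXiv:0711.4405.

\bibitem{HD} R.~Hearn, E.~Demaine, {\em PSPACE-completeness of sliding-block puzzles and other problems through the nondeterministic constraint logic model of computation}, Theoret. Comput. Sci. {\bf 343} (2005), 72--96.

\bibitem{HL} M.~Hedden, A.~S.~Levine, {\em A surgery formula for knot Floer homology}, Quantum Topol. {\bf 15} (2024); arXiv:1901.02488.

\bibitem{He} J.~Hempel, {\em Positive Heegaard diagrams}, arXiv preprint.

\bibitem{Ho1} K.~Honda, {\em On the classification of tight contact structures I}, Geom. Topol. {\bf 4} (2000), 309--368.

\bibitem{Ho2} K.~Honda, {\em Gluing tight contact structures}, Duke Math. J. {\bf 115} (2002), 435--478.

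\bibitem{HKM1} K.~Honda, W.~Kazez, G.~Mati\'c, {\em Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. {\bf 169} (2007), 427--449.

\bibitem{HKM2} K.~Honda, W.~Kazez, G.~Mati\'c, {\em On the contact class in Heegaard Floer homology}, J. Differential Geom. {\bf 83} (2009), 289--311.

\bibitem{HKM3} K.~Honda, W.~Kazez, G.~Mati\'c, {\em The contact invariant in sutured Floer homology}, Invent. Math. {\bf 176} (2009), 637--676.

\bibitem{Ju} A.~Juh\'asz, {\em Floer homology and surface decompositions}, Geom. Topol. {\bf 12} (2008), 299--350.

\bibitem{KMVW} \c C.~Kutluhan, G.~Mati\'c, J.~Van Horn-Morris, A.~Wand, {\em Filtering the Heegaard Floer contact invariant}, arXiv:1603.02673.

\bibitem{La} M.~Lackenby, {\em Some conditionally hard problems on links and 3-manifolds}, Discrete Comput. Geom. {\bf 58} (2017), 580--595.

\bibitem{MOS} C.~Manolescu, P.~Ozsv\'ath, S.~Sarkar, {\em A combinatorial description of knot Floer homology}, Ann. of Math. {\bf 169} (2009), 633--660.

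\bibitem{MOST} C.~Manolescu, P.~Ozsv\'ath, Z.~Szab\'o, D.~Thurston, {\em On combinatorial link Floer homology}, Geom. Topol. {\bf 11} (2007), 2339--2412.

\bibitem{Mu} K.~Mulmuley, {\em A fast parallel algorithm to compute the rank of a matrix over an arbitrary field}, Combinatorica {\bf 7} (1987), 101--104.

\bibitem{Oz} B.~Ozbagci, {\em Contact handle decompositions}, Topology Appl. {\bf 158} (2011).

\bibitem{OSS} P.~Ozsv\'ath, A.~Stipsicz, Z.~Szab\'o, {\em A combinatorial description of the $U^2=0$ version of Heegaard Floer homology}, Int. Math. Res. Not. (2011).

\bibitem{OS1} P.~Ozsv\'ath, Z.~Szab\'o, {\em Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. {\bf 159} (2004), 1027--1158.

\bibitem{OS2} P.~Ozsv\'ath, Z.~Szab\'o, {\em Heegaard Floer homology and contact structures}, Duke Math. J. {\bf 129} (2005), 39--61.

\bibitem{Pl} O.~Plamenevskaya, {\em A combinatorial description of the Heegaard Floer contact invariant}, Algebr. Geom. Topol. {\bf 7} (2007), 1201--1209.

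\bibitem{SW} S.~Sarkar, J.~Wang, {\em An algorithm for computing some Heegaard Floer homologies}, Ann. of Math. {\bf 171} (2010), 1213--1236.

\bibitem{Sc} S.~Schleimer, {\em Sphere recognition lies in NP}, in: {\em Low-dimensional and symplectic topology}, Proc. Sympos. Pure Math. {\bf 82}, Amer. Math. Soc., 2011.

\end{thebibliography}
\end{document}
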